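\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\g{\gamma}
\newcommand\G{\Gamma}
\newcommand\La{\Lambda}
\newcommand\bd{\partial}
\newcommand\inv{^{-1}}
\newcommand\cT{{\mathcal T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Orbits at infinity]{Which hyperbolic groups are determined by their orbits at infinity?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the boundary actions of all torsion-free hyperbolic groups
up to topological orbit equivalence. For a one-ended group, the
partition of the boundary into orbits determines the JSJ decomposition,
including the isomorphism types of the rigid vertex groups and the way
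they are glued, except that of a hanging surface it retains only the
orientability and the total attaching degrees. For a free product it
determines the one-ended factors to the same extent, and forgets the
free rank. Thus a non-elementary group is determined by its orbits at
infinity exactly when it is one-ended and its JSJ decomposition contains
no surface.

The main step is a rigidity theorem for orbit preserving homeomorphisms
of the limit set of a rigid vertex group, which holds even when that
limit set is totally disconnected. The equivalences are built from a
recoding theorem for Markov maps of the interval.
\end{abstract}

\maketitle

\section*{Introduction}

A hyperbolic group acts on its Gromov boundary. Suppose we forget the
action and keep only the partition of the boundary into orbits. How much
of the group is left? As a Borel equivalence relation this partition is
hyperfinite, whatever the group \cite{MSa}. Here we keep the topology as
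well.

\begin{defn}
An {\em orbit equivalence} between actions of $\G$ on $X$ and $\G'$ on
$X'$ is a homeomorphism $h:X\to X'$ with $h(\G x)=\G'h(x)$ for all $x$.
\end{defn}

No continuity is required of the group elements involved. On the Cantor
set this relation is very coarse \cite{GPS}. Fisher and Whyte \cite{FW}
discovered that on connected spaces it is often as fine as conjugacy. By
extending a theorem of Sierpi\'nski, they showed that orbit equivalences
are equivariant when fixed sets do not locally disconnect, and deduced
that the boundary action of a hyperbolic group with no splitting over a
virtually cyclic group is rigid. Their conclusion fails as soon as there
is a splitting, since an element of an edge group can be applied to just
one side of a cut pair. We give the classification for all torsion-free
groups.

Let $\G$ be torsion-free, hyperbolic and one-ended, and not a closed
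surface group. Its canonical JSJ decomposition \cite{Bo} is a bipartite
graph of groups. The vertices of one class are infinite cyclic. Those of
the other are either {\em rigid}, or are compact {\em hanging surfaces}
attached along their boundary circles. To {\em orient} the decomposition
is to choose a generator $z_c$ of each cyclic vertex group and an
orientation of each orientable hanging surface. For a surface $v$ and a
cyclic vertex $c$, let $d(v,c)$ be the sum of the absolute degrees with
which the boundary circles of $v$ are attached to $c$. If $v$ is
orientable, write $d=d^++d^-$ according to the signs of the degrees.

\begin{defn}\label{def:skeleton}
Two such groups have {\em the same skeleton} if, for some orientations,
there is a type preserving bijection between the vertices of their JSJ
decompositions such that:
\begin{enumerate}
\item after the surface vertices are deleted, the bijection is induced
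by an isomorphism of the remaining, possibly disconnected, graphs of
groups which preserves the generators $z_c$;
\item corresponding surfaces are both orientable with the same numbers
$d^\pm(v,c)$, or both non-orientable with the same numbers $d(v,c)$.
\end{enumerate}
A closed surface group has the same skeleton as the closed hyperbolic
surface groups of the same orientability, and no others.
\end{defn}

\begin{theorem}\label{thm:oneended}
Two one-ended torsion-free hyperbolic groups have orbit equivalent
boundary actions if and only if they have the same skeleton.
\end{theorem}

\begin{theorem}\label{thm:free}
Two torsion-free hyperbolic groups with infinitely many ends have orbit
equivalent boundary actions if and only if there is a bijection between
the one-ended factors of their Grushko decompositions under which
corresponding factors have the same skeleton.
\end{theorem}

Since the boundary detects the number of ends, this is a complete
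classification.

\begin{corollary}\label{cor:determined}
Let $\G$ be a non-elementary torsion-free hyperbolic group. If $\G$ is
one-ended, is not a surface group and has no hanging surface, then every
torsion-free hyperbolic group with an orbit equivalent boundary action is
isomorphic to $\G$. In all other cases there are infinitely many pairwise
non-isomorphic such groups.
\end{corollary}

For example, glue three orientable surfaces of positive genus, each with
one boundary circle, along that circle. All the resulting groups have the
same orbit structure at infinity, although they fall into infinitely many
commensurability classes \cite{DST}. So the commensurability statement in
\cite{FW} does not extend to groups that split.

The closest earlier results concern coarser relations. Quasi-isometry
types and boundaries of free products are described in \cite{PW,MS}.
Cashen and Martin \cite{CMar} reduce the homeomorphism classification of
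boundaries of one-ended groups to a relative problem for the rigid vertex
groups, and do the same for quasi-isometry under a relative rigidity
hypothesis. For orbit equivalence we solve the relative problem with no
hypothesis (Theorem \ref{thm:rigid}). The proof starts from the Baire
category argument of \cite{FW}. Its use of minimal cut sets is suggested
by the work of Cashen and Macura on free groups \cite{CMac}, and it ends
with the strong accessibility theorem of Louder and Touikan \cite{LT}.

Hanging surfaces are known to be flexible for quasi-isometries \cite{BN},
and Markov maps are used for a related purpose in \cite{HL}. The
description of Fuchsian orbits by Markov maps is due to Bowen and Series
\cite{BS}; see \cite{MM,LMM} for recent orbit equivalences between
Fuchsian groups and circle maps. For closed surfaces, the disappearance
of the genus parallels the almost equivalence of geodesic flows
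\cite{Fr,DS}. We need a version relative to the boundary circles, which
we prove directly.

\section{Splittings and Boundaries}

All groups below are torsion-free and hyperbolic. We write $\g^+$ and
$\g^-$ for the attracting and repelling points of $\g\ne1$. A family of
sets is {\em null} if for each $\epsilon>0$ only finitely many members
have diameter greater than $\epsilon$.

By a {\em splitting} of $\G$ we mean a cocompact action on a bipartite
tree $\cT$ with infinite cyclic edge groups, in which the vertex groups
of one class are maximal cyclic subgroups, those of the other are not
cyclic, and the groups of distinct edges at a non-cyclic vertex intersect
trivially. Cyclic vertices have finite valence. Each vertex group $\G_x$
is quasiconvex, and we denote its limit set by $\La_x$. For cyclic $c$ we
call $\La_c$ a {\em pair}. We use the following standard description of
the boundary \cite[\S1]{Bo}, \cite{CMar}.

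\begin{enumerate}
\item[(T1)] $\bd\G$ is the disjoint union of $\bigcup_x\La_x$ and the set
of ends of $\cT$. A point of a pair $\La_c$ lies in the limit sets of $c$
and its neighbors only. Any other point of a set $\La_v$ lies in no other
vertex limit set; we call such points {\em ordinary}.
\item[(T2)] For an edge $(c,v)$ with $c$ cyclic, let the {\em half-space}
$B(c,v)$ consist of the points outside $\La_c$ that belong to the side of
the edge containing $v$. It is open. For fixed $v$ the sets
$\bd\G\setminus B(c,v)$ are disjoint and form a null family. The
half-spaces along a ray are a neighborhood basis of its end.
\end{enumerate}

If $\G$ is one-ended, then $\bd\G$ is a locally connected continuum
without cut points \cite{BM,Sw}. It is a circle only for closed surface
groups \cite{CJ,Ga}. Otherwise Bowditch's JSJ tree, with a cyclic vertex
inserted in each edge that lacks one, is a splitting with these further
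properties \cite{Bo}.

\begin{enumerate}
\item[(T3)] Half-spaces are connected. Two points separate $\bd\G$ if and
only if they lie in the limit set of a single cyclic or surface vertex.
\item[(T4)] A homeomorphism $h:\bd\G\to\bd\G'$ induces a type preserving
isomorphism of JSJ trees with $h(\La_x)=\La_{hx}$. It preserves or
reverses the cyclic order on the limit set of each surface vertex.
\end{enumerate}

Pairs of pants count as surfaces, and if $\G$ does not split then the
tree is a single rigid vertex. For any $\G$, the components of $\bd\G$
with more than one point are the boundaries of the conjugates of the
one-ended Grushko factors, and these conjugates are their stabilizers.
Finally we need the following consequence of the finiteness of the JSJ
hierarchy.

\begin{theorem}[Strong Accessibility, \cite{LT}]\label{thm:LT}
There is no infinite sequence of one-ended torsion-free hyperbolic groups
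$\G_0,\G_1,\dots$ in which each $\G_i$ has a non-trivial JSJ tree and
$\G_{i+1}$ is a free factor of a rigid vertex group of $\G_i$.
\end{theorem}

\section{Rigid Vertex Groups}

Let $v$ be a rigid vertex of the JSJ tree of $\G$. Put $G=\G_v$ and
$\La=\La_v=\bd G$.

\begin{theorem}[Rigid Vertices Are Orbit Rigid]\label{thm:rigid}
Let $g$ be a homeomorphism of $\La$ which permutes the pairs contained in
$\La$, and suppose $g(x)\in Gx$ for all but countably many $x$. Then
$g\in G$.
\end{theorem}

Let $M$ be obtained from $\La$ by collapsing each pair to a point, which
we call {\em special}. By (T2), $M$ is also obtained from $\bd\G$ by
collapsing a null family of disjoint closed sets, so it is a locally
connected metrizable continuum. For $1\ne\g\in G$, the set
$\Fix(\g)\subset M$ is one special point or two ordinary points, and
$\langle\g\rangle$ acts properly and cocompactly on its complement. If
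the complement is connected, it therefore has exactly two ends, which
correspond to $\g^+$ and $\g^-$. A compact set that fails to separate the
ends misses a path joining connected neighborhoods of them. So separating
the ends is a closed condition on compact sets.

\begin{lemma}\label{lem:nocut}
No set of at most two points separates $M$.
\end{lemma}

\begin{proof}
A separating set of ordinary points would separate $\bd\G$, contrary to
(T1) and (T3). If $q$ is special, then $M\setminus\{q\}$ is the image of
a half-space. So it is connected and has two ends. Let $N_q$ be the
compact set consisting of $q$ and the points which separate these ends.

If $\{q,r\}$ separates $M$, every complementary component accumulates at
$q$, because $r$ is not a cut point. Hence $r\in N_q$. Conversely any two
points of $N_q$ separate $M$. This is clear if one of them is $q$.
Otherwise an arc running from near one end to near the other passes
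through both, and together they cut off the intermediate points of the
arc from both ends.

Suppose $N_q\ne\{q\}$. An ordinary point of $N_q$ and one of its
translates under the stabilizer of $q$ would separate $M$. So $N_q$
consists of special points, and is countable. By the last paragraph
$N_r=N_q$ for every $r\in N_q$. Since $N_r$ is invariant under the
stabilizer of $r$, the point $r$ is not isolated in it. Thus $N_q$ is
perfect, a contradiction.
\end{proof}

\begin{lemma}\label{lem:shear}
If $g\notin G$, then after composing $g$ with an element of $G$ and
possibly inverting it, there is $1\ne p\in G$ such that $\{p^-,p^+\}$ is
a pair, $g$ is the identity near $p^-$, and $g=p$ near $p^+$.
\end{lemma}

\begin{proof}
Regard $g$ as a homeomorphism of $M$. Let $W$ be the closed set of points
near which $g$ agrees with no element of $G$. On each component $U$ of
$M\setminus W$ it agrees with a single element $\g_U$, so
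$W\ne\emptyset$.

We claim that $W$ has an isolated point. If not, by Baire's theorem we
may assume that $g$ is the identity on $W\cap V$, where $V\ne M$ is an
open ball of radius $8\epsilon$ about some $w\in W$. Consider the
components $U$ with $\g_U\ne1$ which meet the $\epsilon$-ball $V_0$ about
$w$. Each has at most two frontier points in $V$, since these are fixed
by $\g_U$. By Lemma \ref{lem:nocut} its closure is not contained in $V$.
So $U$ crosses each of the three shells
\[
\{x: j\epsilon<d(x,w)<(j+2)\epsilon\},\qquad j=1,3,5,
\]
and one of the shells contains no frontier point of $U$. If there were
infinitely many such $U$, infinitely many would share this shell and
accumulate at a point of its middle sphere. A connected neighborhood of
that point inside the shell would lie in two of them, which is absurd. So
there are finitely many. Away from their closures $g$ is the identity on
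$V_0$. Hence $W\cap V_0$ is finite, and the claim follows.

Let $q$ be isolated in $W$. Each component of a small connected open
neighborhood of $q$, with $q$ removed, accumulates at $q$. The elements
of $G$ which give $g$ on these components therefore agree at $q$, and
they are not all equal. So some $\g\ne1$ fixes $q$. Near each end of
$M\setminus\Fix(\g)$ which converges to $q$, the map $g$ is a single
element of $G$. Both ends must then converge to $q$, so $q$ is special.
Normalize $g$ to be the identity near one end. Near the other it is an
element $p\ne1$ fixing $q$, and after inverting $g$ if necessary that end
is attracting for $p$. These identities lift to $\La$, where ordinary
points are dense.
\end{proof}

\begin{lemma}\label{lem:mincut}
Let $q$ be special, and suppose some finite set separates the ends of
$M\setminus\{q\}$. A compact subset of $M\setminus\{q\}$ contains only
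finitely many such sets of the least possible cardinality.
\end{lemma}

\begin{proof}
Otherwise distinct minimal sets $S_i$ converge to a set $S$. It separates
the ends, so it has the same cardinality. Choose small disjoint closed
balls $D_z$ about the points $z\in S$. For large $i$ each contains
exactly one point $z_i$ of $S_i$. Let $L_i$ be the component of
$M\setminus(S_i\cup\{q\})$ containing the first end. By minimality, every
point of $S_i$ lies in the frontier of $L_i$, and also in that of the
component containing the second end.

Cover the frontiers of the balls by finitely many connected open sets
whose closures miss $S\cup\{q\}$. For large $i$, each of them is
contained in $L_i$ or disjoint from it. So there are large $i\ne j$ for
which $L_i$ and $L_j$ agree near these frontiers. Choose $z$ with
$z_i\ne z_j$. The set $(L_i\triangle L_j)\cap D_z$ has its frontier in
$\{z_i,z_j\}$. It contains other points, since near $z_i$ membership in
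$L_j$ is constant, while membership in $L_i$ is constant on no punctured
neighborhood. This contradicts Lemma \ref{lem:nocut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose $g\notin G$, and normalize it as in Lemma \ref{lem:shear}. In
particular the JSJ tree of $\G$ is non-trivial. Powers of $g\inv$
compress long stretches along the axis of $p$ into a bounded one:
\begin{enumerate}
\item[$(*)$] for every compact $S\subset\La\setminus\{p^\pm\}$ there is a
compact $R\subset\La\setminus\{p^\pm\}$ with $g^{-k}p^jS\subset R$
whenever $0\le j\le k$.
\end{enumerate}
To see this, choose an open neighborhood $U^-$ of $p^-$ on which $g=1$
and which misses $p^jS$ for all $j\ge0$. Choose an open neighborhood
$U^+$ of $p^+$ on which $g=p$, which misses $S$, and with
$pU^+\subset U^+$. Then $p^jS$ misses $g^kU^-=U^-$ and
$g^kU^+=p^kU^+$, so $R=\La\setminus(U^-\cup U^+)$ works. Let $q\in M$ be
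the image of $p^\pm$.

\smallskip
{\em Case 1: $p^+$ and $p^-$ lie in different components of $\La$.} Some
clopen set contains one and not the other. It splits only finitely many
pairs, and their images other than $q$ separate the ends of
$M\setminus\{q\}$. Apply $(*)$ to the preimage of a separating set of
least cardinality. We obtain arbitrarily many such sets inside one
compact set, contrary to Lemma \ref{lem:mincut}.

\smallskip
So $p^\pm$ lie in a component $\bd\G_1$, where $\G_1$ is a one-ended free
factor of $G$. Then $p\in\G_1$, and $g$ preserves $\bd\G_1$.

\smallskip
{\em Case 2: $\{p^\pm\}$ separates $\bd\G_1$.} Let $A$ be one
complementary component and $B$ the union of the others. Every component
accumulates at both $p^-$ and $p^+$, so it is preserved by $g$ and hence
by $p$. Let $S\subset\La$ be the preimage of a path in $M\setminus\{q\}$
from the image of $A$ to the image of $B$, and take $R$ from $(*)$. No
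component of $R$ meets both of the closed sets $A\cap R$ and $B\cap R$.
So $R$ is a disjoint union of compact sets $R_A\supset A\cap R$ and
$R_B\supset B\cap R$. Only finitely many pairs meet both. Each set
$g^{-k}p^jS$ meets $A$ and $B$ and is the preimage of a connected subset
of $M$, so it contains one of these pairs. But for large $k$ arbitrarily
many of these sets are pairwise disjoint, a contradiction.

\smallskip
In particular $\bd\G_1$ is not a circle, and $g$ acts on the JSJ tree of
$\G_1$.

\smallskip
{\em Case 3: $p$ has an axis in this tree.} Then $g$ preserves the axis,
fixes the vertices near one end and translates those near the other. This
is impossible.

\smallskip
Thus $p$ fixes a vertex $w$. By (T3) and Case 2, $w$ is rigid and
$p^\pm$ are ordinary points of $\La_w$. So $g$ preserves $\La_w$ and
permutes the pairs of the JSJ tree of $\G_1$ which it contains. If
$x\in\La_w$ is ordinary and $g(x)=\g x$ with $\g\in G$, then $\g$
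preserves the component $\bd\G_1$, and by (T1) it fixes $w$. So
$g|\La_w$ satisfies the hypotheses of the theorem for $(\G_1,w)$. It is
not a group element, being the identity near $p^-$ and $p$ near $p^+$.
Repeating the argument forever contradicts Theorem \ref{thm:LT}.
\end{proof}

\begin{corollary}\label{cor:necessary}
One-ended groups with orbit equivalent boundary actions have the same
skeleton.
\end{corollary}

\begin{proof}
Let $h:\bd\G\to\bd\G'$ be an orbit equivalence, and suppose first that
the boundaries are not circles. By (T1), two non-cyclic vertices are in
the same orbit exactly when their limit sets contain equivalent ordinary
points, and two cyclic vertices exactly when their pairs contain
equivalent points. So the tree isomorphism of (T4) induces a bijection
between orbits of vertices. Choose the generators $z_c$ equivariantly.
Since $z_c^+$ and $z_c^-$ lie in different orbits, the rule
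$z_{hc}^+=h(z_c^+)$ gives an equivariant choice for $\G'$.

Let $v$ be rigid and $\g\in\G$. Choose $\delta\in\G'$ taking $h\g v$ to
$hv$. Theorem \ref{thm:rigid} applies to $\delta h\g h\inv$ on
$\La_{hv}$, so $h\g=\g'h$ on $\La_v$ for some $\g'\in\G'$. The same holds
for $h\inv$. Hence $h$ conjugates $\G_v$ onto $\G'_{hv}$, and induces a
bijection between orbits of edges at rigid vertices. The group of such an
edge $e=(c,v)$ is generated by $z_c^d$, where $d$ is the number of edges
at $c$ in the orbit of $e$. This number is preserved, so conjugation by
$h$ sends $z_c^d$ to $z_{hc}^d$. This proves condition (1) of Definition
\ref{def:skeleton}.

Let $v$ be a surface vertex and $\g\in\G$. By Baire's theorem
$h\g h\inv$ agrees with some $\g'\in\G'$ on a non-empty open subset of
$\La_{hv}$. The two maps then have the same effect on the vertex $hv$ and
on its cyclic order. So invariant choices of cyclic orders on the orbits
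of $v$ and $hv$ correspond under $h$. Such a choice is an orientation of
the surface, and an edge $(c,v)$ is positive when $z_c^+$ immediately
follows $z_c^-$ in $\La_v$. Now $d(v,c)$ and $d^\pm(v,c)$ count the edges
of the tree, or those of one sign, from $c$ to the orbit of $v$. So they
are preserved. If the boundaries are circles, the same use of Baire's
theorem shows that orientability is preserved.
\end{proof}

\section{Markov Maps of the Interval}

Flexibility in dimension one comes from the fact that graphs of functions
cross.

\begin{lemma}[Staircases]\label{lem:stair}
Let the open intervals $I$ and $J$ be divided into consecutive open
intervals $A_i$ and $B_i$, $i\in\Z$. Let $f_i:I\to B_i$ and
$g_i:J\to A_i$ be increasing embeddings. Then some increasing
homeomorphism $I\to J$ is given piecewise by the maps $f_i$ and
$g_i\inv$, with a discrete set of breakpoints.
\end{lemma}

\begin{proof}
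By the intermediate value theorem, $g_i\inv$ agrees with $f_i$ at a point
$a_i\in A_i$ and with $f_{i+1}$ at a point $b_i\in A_i$. Necessarily
$a_i<b_i$. Use $g_i\inv$ on $[a_i,b_i]$ and $f_{i+1}$ on
$[b_i,a_{i+1}]$.
\end{proof}

Fix a finite set of colors. We treat two cases together. In the {\em
oriented case} all maps are increasing. In the {\em unoriented case}
decreasing maps are allowed, and the colors carry an involution.

A {\em system} is a finite disjoint union $X$ of oriented open intervals,
with a countable dense colored subset $D$ and an equivalence relation on
$X\setminus D$. An {\em isomorphism} between intervals of two systems is
an increasing homeomorphism carrying the structure of one to that of the
other. A homeomorphism $u$ between open subintervals of $X$ is {\em
inner} if $u(x)$ is equivalent to $x$ for $x\notin D$, and for $x\in D$
the point $u(x)$ lies in $D$ and has the same color as $x$, or the
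conjugate color if $u$ is decreasing.

\begin{defn}
A {\em generator} of a system is a map $T:X\setminus Q\to X$, where
$Q\subset D$ is closed in $X$ and accumulates at both ends of every
component of $X$, such that:
\begin{enumerate}
\item each component of $X\setminus Q$, called a {\em branch}, is mapped
by an inner homeomorphism onto a component of $X$, its {\em target};
\item $D=\bigcup_{n\ge0}T^{-n}Q$;
\item equivalent points $x,y$ satisfy $T^mx=T^ny$ for some $m,n\ge0$.
\end{enumerate}
\end{defn}

The branches are the edges of a directed graph on the components of $X$.
Call such a graph {\em irreducible} if it is strongly connected and, in
the unoriented case, has a cycle along which the composite map is
decreasing.

\begin{theorem}[All Markov Systems Are Alike]\label{thm:markov}
Suppose two systems have generators with irreducible graphs, and every
color occurs in each. Then any component of one is isomorphic to any
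component of the other.
\end{theorem}

A {\em pattern} is an open interval with a countable closed colored
subset, together with a target and a direction for each complementary
interval, taken up to increasing homeomorphism. The {\em diagram} of a
generator is the list of the patterns on the components of $X$. The
diagram determines the system. Indeed, an identification of two diagrams
extends, by pulling back along branches, to an order isomorphism between
the dense sets $D$, and so to a conjugacy. Conversely, any finite list of
patterns whose closed sets accumulate at both ends is a diagram: use
intervals of length $1$ and affine branches of length less than $1/2$.

Let $W$ be a union of components of $X$. A {\em marking} of $W$ is a
choice, in each of its components, of a bi-infinite sequence of branches
with disjoint closures, tending to the two ends. We require that the
unmarked branches in $W$ have targets in $W$ and form an irreducible
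graph on it. We also require that every color, up to conjugation in the
unoriented case, occur at a point of $Q\cap W$ which is not an endpoint
of a marked branch. Under the hypotheses of the theorem $X$ has a
marking, since only finitely many branches and points need be avoided.

Given a marking and $x\in W$, let $P(x)$ be the first of $x,Tx,\dots$
that lies in a marked branch. Let $K\subset W$ be the closed set where
$P$ is undefined. The components of $W\setminus K$ are called {\em gaps},
and $P$ maps each onto a marked branch. A point of $K$ is {\em two-sided}
if it is not an endpoint of a gap. An open interval $I\subset W$ is {\em
full} if $K\cap I$ accumulates at both its ends. The components of $W$
are full. An {\em unmarked cylinder} is an interval mapped onto a
component of $W$ by a composition of unmarked branches. Such a map $u$ is
inner and satisfies $P\circ u=P$, with equality of domains.

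\begin{lemma}\label{lem:marking}
\begin{enumerate}
\item An open interval meeting $K$ contains unmarked cylinders with any
given target in $W$ and any allowed direction. So it contains two-sided
points of $D$ of every color, and gaps mapped increasingly onto any given
marked branch.
\item Any two full intervals are related by an inner homeomorphism $u$,
of any allowed direction, with $P\circ u=P$.
\item Any component of $W$ can be cut into full intervals along a closed
set of two-sided points of $D$ whose order type and colors are those of a
given pattern.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By irreducibility it suffices to find one unmarked cylinder. A point
of $K\setminus D$ lies in unmarked cylinders of every length, and these
shrink to it because $D$ is dense. A point of $K\cap D$ is carried by
unmarked branches to some $q\in Q$. On one side of $q$ there are no
marked branches nearby. On that side either small unmarked branches
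accumulate at $q$, or an unmarked branch ends at $q$. In the latter case
use the unmarked branches near the ends of its target.

(2) Divide the two intervals into pieces that meet $K$, and apply Lemma
\ref{lem:stair} to inverses of the increasing maps given by (1). To
reverse the direction, pass through a decreasing unmarked cylinder.

(3) By (1), the two-sided points of $D$ in the component form a countable
dense order $L$ without endpoints, in which every color is dense. Enlarge
the closed set of the pattern to a countable dense set with every color
dense. Cantor's back and forth argument gives a color preserving order
isomorphism onto $L$. The set $L$ accumulates at both ends of the
component and on both sides of each of its own points. Hence the image of
the closed set is closed, and its complementary intervals are full.
\end{proof}

\begin{lemma}[Replacement]\label{lem:replace}
Suppose $W$ is marked. Choose any set of branches with targets in $W$,
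none of them an unmarked branch in $W$. In the diagram, replace each by
an arbitrary pattern with targets in $W$. The result is the diagram of
another generator of the same system.
\end{lemma}

\begin{proof}
For each chosen branch, cut its target according to the pattern, mirrored
if the branch is decreasing. Map the pieces onto their prescribed targets
by maps $u$ from Lemma \ref{lem:marking}(2). Put $T_1=u\circ T$ on this
branch, and $T_1=T$ on the branches not chosen.

Let $Y$ be the union of the branches of $T$ other than the unmarked
branches in $W$. Since $P\circ u=P$ and the cuts lie in $K$, the
$T$-orbit and the $T_1$-orbit of any point visit the same sequence of
points of $Y$. If this sequence is infinite, then the point is not in
$D$, and it shares a visit with every equivalent point. If it is finite,
the $T_1$-orbit either stops in $D$, or reaches $K$ and is a $T$-orbit
from then on. As all our maps are inner, conditions (2) and (3) for $T_1$
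follow from those for $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markov}]
Call the systems $X,X'$ and the given components $X_0,X'_0$. Fix a color
$a$ and mark $X$. Replace each marked branch by three increasing branches
with target $X_0$, separated by points of color $a$, and mark only the
middle one. Do the same in $X'$. Now all endpoints of marked branches
have color $a$.

Let $\Delta_0$ be the union of the two diagrams, altered so that the
marked branches of $X$ have target $X_0'$ and those of $X'$ have target
$X_0$. We show that in the system with diagram $\Delta_0$, the components
indexed by $X_0$ and $X_0'$ are both isomorphic to the original $X_0$.
The theorem then follows by symmetry.

A {\em run} is an interval between consecutive marked branches of $X'$,
with the pattern it carries. Choose a bijection $\rho\mapsto m_\rho$ from
the runs to the marked branches of $X$. Obtain $\Delta_1$ from $\Delta_0$
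by replacing each $m_\rho$ by $\rho$. By Lemma \ref{lem:replace}, with
$W$ the part indexed by $X'$, the two diagrams give isomorphic systems.
So it is enough to realize $\Delta_1$ on the system consisting of the
original $X$ and one extra copy of $X_0$ for each component of $X'$. Here
copies of a point are equivalent or have the same color. Below, $P$ and
$K$ refer to the marking of the original $X$.

On unmarked branches of $X$ put $T_1=T$. On $m_\rho$, apply $T$, cut
$X_0$ according to $\rho$, and map the pieces onto the prescribed copies
of $X_0$ by Lemma \ref{lem:marking}(2). Now consider the copy of $X_0$
belonging to a component of $X'$ whose runs are $(\rho_k)_{k\in\Z}$. In
it choose an increasing sequence of gaps $J_k$, tending to both ends,
such that $P$ maps $J_k$ increasingly onto $m_{\rho_k}$. Put
$T_1=T_1\circ P$ on $J_k$. The endpoints of $J_k$ have color $a$. The
intervals between consecutive $J_k$ are full, since $K$ has no isolated
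points. Map them increasingly onto the original $X_0$ by Lemma
\ref{lem:marking}(2). The map $T_1$ has inner branches and diagram
$\Delta_1$.

To see that it is a generator, let $y_1,y_2,\dots$ be the visits of the
$T$-orbit of $x\in X$ to marked branches. When $T_1y_n$ is defined, it is
a copy of a point at which $P$ equals $y_{n+1}$, or of a point of $K$ if
$y_n$ is the last visit. It can be undefined only for the last visit. By
induction, the $T_1$-orbit of any copy of $x$ passes through all the
points $T_1y_n$. If there are finitely many visits, this orbit either
stops in $D$ or reaches $K$ in the original $X$, after which it is a
$T$-orbit. We conclude as in Lemma \ref{lem:replace}.
\end{proof}

\section{Hanging Surfaces}

In this section $\G$ and $\G'$ have splittings $\cT$ and $\cT'$ related
as in Definition \ref{def:skeleton}. They need not be the JSJ splittings.

\begin{theorem}[Hanging Surfaces Are Flexible]\label{thm:flexible}
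The boundary actions of $\G$ and $\G'$ are orbit equivalent.
\end{theorem}

For a surface vertex $v$, give the interior of the surface a hyperbolic
metric of finite area. Its circle at infinity $S_v$ is obtained from
$\La_v$ by collapsing the pairs, which become the cusps. We identify
cusps with neighbors of $v$. Choose one $v$ in each orbit, and a vertex
$v'$ in the corresponding orbit of $\cT'$. Orient $S_v$ and $S_{v'}$,
using the orientations of the surfaces if they have them. Color a cusp
$c$ by its orbit in the tree and by a sign, which records whether $z_c^+$
immediately follows or precedes $z_c^-$. For non-orientable surfaces the
involution changes the sign. By hypothesis the same colors occur for $v$
and $v'$.

\begin{lemma}\label{lem:surface}
There are open arcs $I_v\subset S_v$ and $I_{v'}\subset S_{v'}$, neither
of them dense, and an increasing homeomorphism $H_v:I_v\to I_{v'}$ which
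matches the cusps and their colors, and on the other points carries the
$\G_v$-orbit relation to the $\G'_{v'}$-orbit relation.
\end{lemma}

\begin{proof}
Lift an ideal triangulation of the surface to the plane. A directed path
through the triangles turns left or right in each. Call a path through
three triangles a {\em state} if its turns are $LLR$ or $RRL$, and attach
to it the open arc beyond its last edge. The group $\G_v$ acts freely on
states, with finitely many orbits. Let $X$ be the disjoint union of the
arcs of a set of representatives. For $x\in X$, continue the path toward
$x$ until the next state is completed, allowing overlaps. If this happens
and $x$ lies in the arc of the new state, let $Tx$ be the image of $x$
under the element taking that state to its representative.

A sequence of turns with only finitely many states is eventually constant
or eventually alternating. So the set $D$ of points with finite
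$T$-orbit consists of the cusps and finitely many further orbits. Give
each further orbit an auxiliary self-conjugate color of its own. Rays to
points in the same orbit eventually agree up to $\G_v$, so $T$ generates
the orbit relation off $D$. The branches reached by the turns $L^nR$ and
$R^nL$, for large $n$, accumulate at the two ends of each arc. Thus $T$
is a generator. The orientation preserving subgroup of $\G_v$ is a
lattice, so it moves any non-dense arc into any non-empty open set. Hence
every state is followed by translates of every other, by elements of
either orientation if the surface is non-orientable. So the graph is
irreducible, and we are in the oriented case exactly when the surface is
orientable.

The number of auxiliary colors can always be increased by one. Use Lemma
\ref{lem:replace} to make a marked branch $b$ map increasingly onto its
own component. Exactly one point stays in $b$ forever. Add its class to
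$D$ with a new auxiliary color, and replace $Tx$ by $T^{n+1}x$, where
$n\ge0$ is least with $T^nx\notin b$. This is a generator of the new
system, and it retains the unmarked branches, so its graph is
irreducible. We may therefore give $v$ and $v'$ the same auxiliary colors
and apply Theorem \ref{thm:markov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}]
{\em Blocks.} A {\em block} is a component of what remains of $\cT$ when
the surface vertices and their edges are deleted. By condition (1) of
Definition \ref{def:skeleton}, blocks in corresponding orbits have
isomorphic stabilizers and are equivariantly isomorphic. This also gives
equivariant homeomorphisms of their vertex limit sets, preserving the
points $z_c^\pm$. Fix one such map $\phi$ for each orbit of blocks, and
call the maps $\g'\phi\g$ {\em block maps}.

{\em Cells.} The {\em type} of an edge $e=(c,w)$ at a surface vertex $w$
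is the orbit of $w$, together with the sign of $e$ if the surface is
orientable. Let $v$ represent this orbit. Fix a point $x_v\in I_v$ which
is not a cusp, and put $x_{v'}=H_v(x_v)$. The line $S_w\setminus\{c\}$ is
directed from $z_c^-$ to $z_c^+$. Cut it along one $\G_e$-orbit of points
of $\G x_v$, chosen equivariantly in $e$. The resulting open arcs,
indexed by $\Z$, are the {\em cells} of $e$.

The group $\G$ acts freely on cells. By Lemma \ref{lem:stair} we can
choose, equivariantly, homeomorphisms $u_\sigma:\sigma\to I_v$ which are
piecewise given by elements of $\G$. We make them orientation preserving
if the surface is orientable, and increasing for the direction of the
line otherwise. For each cusp $q\in\sigma$ choose, again equivariantly,
an element $\g_{\sigma,q}$ which gives $u_\sigma$ on one side of $q$. Do
all this for $\G'$ too.

{\em The map.} A {\em matching} of two blocks consists of a block map,
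type preserving bijections between the surface edges at corresponding
cyclic vertices, and order preserving bijections between the cells of
corresponding edges. By condition (2) of Definition \ref{def:skeleton},
every block map extends to a matching. For each cusp $q\in I_v$, fix a
matching of the blocks of $q$ and $H_vq$ which takes the edge $(q,v)$ to
$(H_vq,v')$. This is possible because $H_v$ preserves colors.

Begin with a matching of two base blocks, and work outward. When cells
$\sigma,\sigma'$ of edges leading away from the base have been matched,
put
\[
h=u_{\sigma'}\inv H_v u_\sigma\quad\text{on }\sigma .
\]
For each cusp $q\in\sigma$, match the blocks of $q$ and $hq$ by
translating the fixed matching at $u_\sigma q$ by $\g_{\sigma,q}\inv$ and
$\g_{\sigma',hq}\inv$. Continuing in this way gives an isomorphism
$\cT\to\cT'$. Matched edges have the same type, so the maps on their
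cells preserve the directions of the lines. They combine to a
homeomorphism $S_w\to S_{hw}$, which lifts to $\La_w\to\La_{hw}$. This
lift takes $z_c^\pm$ to $z_{hc}^\pm$: at the incoming cusp because it
preserves the direction, and at the others because $H_v$ preserves signs.
So it agrees with the block maps on pairs. By (T1) we obtain a bijection
$h:\bd\G\to\bd\G'$.

{\em Continuity.} At ends of $\cT$ this follows from (T2). Let
$x_n\to x$, where $x$ is not an end. After passing to a subsequence,
there is a non-cyclic vertex $w$ with $x\in\La_w$ such that either all
$x_n$ lie in $\La_w$, or $x_n\notin B(c_n,w)$ for neighbors $c_n$ of $w$
with $x\notin\La_{c_n}$. The first case is clear. In the second, no
neighbor occurs infinitely often. By (T2) the distances from $x_n$ to
$z_{c_n}^+$ and from $hx_n$ to $hz_{c_n}^+$ tend to zero, and we are back
in the first case. So $h$ is a homeomorphism.

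{\em Orbits.} The boundary is the disjoint union of three invariant sets.
The first consists of the ordinary points of surface vertices. On their
orbits $h$ induces the bijection given by the maps $H_v$. The second
consists of the ends of blocks and the limit sets of their vertices. Each
such point belongs to only one block, so on their orbits $h$ induces the
bijection given by the maps $\phi$.

The third consists of the ends $\xi$ whose rays from the base pass
through infinitely many surface vertices. At the $n$th of these, the ray
leaves by a cusp $q$ in a cell $\sigma$ of the edge by which it entered.
Put $\xi_n=(v,\g_{\sigma,q}\xi)$, where $v$ represents the orbit of that
vertex. By equivariance, $\xi$ and $\eta$ are in the same orbit if and
only if $\xi_n=\eta_m$ for some $n,m$. If we start our recursion from
$H_v$, we get a bijection $\widehat H_v$ from the ends behind the cusps
of $I_v$ to those behind the cusps of $I_{v'}$. The recursion commutes
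with translation by $\G\times\G'$, so
$(h\xi)_n=(v',\widehat H_v\g_{\sigma,q}\xi)$. Hence $\xi$ and $\eta$ are
equivalent if and only if $h\xi$ and $h\eta$ are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oneended}]
By Corollary \ref{cor:necessary} and Theorem \ref{thm:flexible}, it
remains only to construct the equivalences for closed surfaces. Split an
orientable surface along a non-separating curve, so that $d^+=d^-=1$.
Split a non-orientable one along a one-sided curve with non-orientable
complement, so that $d=2$. Then Theorem \ref{thm:flexible} applies.
\end{proof}

\section{Free Products}

\begin{proof}[Proof of Theorem \ref{thm:free}]
An orbit equivalence matches the orbits of components with more than one
point. On these components it restricts to orbit equivalences of the
one-ended factors. So the condition is necessary.

For the converse, consider finitely many compact metric spaces
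$\overline S_i=S_i\sqcup B_i$. Here $S_i$ is a countable set of isolated
points, called letters, and $B_i\ne\emptyset$ carries an equivalence
relation. Each letter has a target index. We assume that the letters of
$S_i$ with target $j$, if there are any, accumulate at every point of
$B_i$. We then write $i\to j$, and we assume this graph is strongly
connected.

Let $X_i$ be the space of words starting in $\overline S_i$ in which each
letter with target $j$ is followed by an element of $\overline S_j$. A
word is infinite or ends at a point of some $B_j$. The topology is that
of the inverse limit obtained by repeatedly replacing letters with copies
of the spaces $\overline S_j$. Finite words are equivalent if their last
entries are, and infinite words if they have a common tail. Any two
discrete sets compactified by $B_i$ are related by a bijection which
extends continuously by the identity on $B_i$; this is the back and forth
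argument used in \cite{MS}. So the spaces $X_i$ and their relation depend
only on the $B_i$ and the graph.

The boundary of a free product, with its orbit relation, is such a space
$\bigsqcup X_i$; see \cite{MS} for the topology. There is one index for
each one-ended factor, with $B_i$ its boundary. There are two for each
cyclic factor, one for positive and one for negative powers, with $B_i$ a
point. A letter is a syllable together with the index of what follows it.
By Theorem \ref{thm:oneended}, it suffices to show that neither the graph
nor the number of one-point spaces $B_i$ matters.

Suppose $i\to j\to k$ but not $i\to k$, so that $i\ne j$. Choose
$a\in S_j$ with target $k$, and a target preserving bijection
$\psi:S_j\setminus\{a\}\to S_j$ extending the identity on $B_j$. Whenever
a letter $s\in S_i$ is followed by $a$, regard $sa$ as one new letter
with target $k$. Whenever it is followed by another letter $b\in S_j$,
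replace $b$ by $\psi(b)$. This recoding is a homeomorphism of each
$X_l$, it preserves the relation, and it adds the arrow $i\to k$. So we
may assume that all arrows are present. Then $X_i\cong\bigsqcup_jX_j$ for
every $i$: split off one initial letter with each target $j\ne i$, and
relabel the remaining initial letters.

Finally choose $a\in S_1$ with target $1$. Remove $a$ from $S_1$, and
introduce an index $0$ with $B_0=\{aaa\cdots\}$ and
$S_0=\{a^n:n\ge0\}$. Give these new letters target $1$, and give target
$0$ to all the old letters that had target $1$. Grouping consecutive
$a$'s identifies the old $X_1$ with the new $X_0$, preserving the
relation. By the last paragraph, adding a one-point space therefore
changes nothing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:determined}]
Without surface vertices the skeleton is the whole graph of groups, which
gives the first statement. Otherwise add handles to the surface or to a
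hanging surface, or add free factors $\Z$. The new groups are hyperbolic
\cite{BF} and have distinct Euler characteristics. Their boundary actions
are orbit equivalent to that of $\G$ by Theorems \ref{thm:oneended},
\ref{thm:flexible} and \ref{thm:free} respectively.
\end{proof}

\section{Some Questions}

We have not treated torsion. It brings in reflections, whose fixed sets
can separate even the boundary of a group that does not split, and then
Theorem \ref{thm:rigid} needs a different proof.

\begin{question}
What is the classification for hyperbolic groups with torsion?
\end{question}

Theorem \ref{thm:markov} uses a Markov structure in an essential way. One
may hope for a statement about the relation alone, in the spirit of
\cite{GPS}.

\begin{question}
Consider minimal orientation preserving actions of countable groups on
the circle which are not conjugate to actions by rotations, and whose
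orbit relations are increasing unions of closed equivalence relations
with finite classes. Are they all orbit equivalent?
\end{question}

\end{document}
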